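\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2.}\ }

\begin{document}

\begin{center}
\Large\bf Stable Boundary Regularity and Semi-continuity of Automorphism Groups without Pseudoconvexity
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract:} We prove a stable extension theorem for arbitrary bounded domains with smooth boundary in $\CC^n$. If biholomorphic maps between convergent sequences of such domains converge on compact sets to a map that is a diffeomorphism of the closures, then they are eventually diffeomorphisms of the closures, and they converge smoothly up to the boundary. Nothing is assumed about the Levi form, the Bergman projection, or the boundary values of the maps. In particular, the identity component of the automorphism group of every smoothly bounded domain extends smoothly to the closure. We deduce semi-continuity theorems, with conjugation by a diffeomorphism, under arbitrary smooth perturbations.
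\end{quote}

\section{Introduction}

What a holomorphic function does deep inside a domain ordinarily says little about what it does at the edge. The function $z^N$, for $N$ large, is invisible on most of the unit disc and oscillates wildly on the circle. One expects symmetries to behave better. A symmetry that hardly moves the inside of an object should hardly move its surface, and it should certainly not tear the surface apart.

This expectation underlies the semi-continuity theorem of Greene and Krantz \cite{GK82}. Let $\Omega_0$ be a smooth strongly pseudoconvex domain with compact automorphism group. Their theorem says that, for every domain $\Omega$ close enough to $\Omega_0$, some diffeomorphism of the closures conjugates $\Aut(\Omega)$ into $\Aut(\Omega_0)$. The proof has three parts. One shows first that the orbits of $\Aut(\Omega)$ keep away from the boundary, so that its elements are close on compact sets to automorphisms of $\Omega_0$. One shows next that they are smooth up to the boundary, and that the closeness persists there. Finally one applies a theorem of Ebin \cite{Ebin} on compact group actions. Greene, Kim, Krantz and Seo \cite{GKKS}, whose paper is our starting point, carried out this program for strongly pseudoconvex domains of finite differentiability; see also \cite{GK85} and, for st ictly pseudoconvex CR manifolds, \cite{Joo}. Greene and Kim \cite{GKim} obtained the first part for convex domains and for pseudoconvex domains of finite type in $\CC^2$. They identified the convergence of the scaling method as the obstacle in higher dimensions.

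The second part is a stable form of Fefferman's extension theorem \cite{Fef}, and it is the harder one to free from hypotheses. The standard approach to smooth extension, due to Bell and Ligocka \cite{BL,Bell81}, uses global regularity of the Bergman projection, and so does Bell's work on convergence up to the boundary \cite{Bell87}. That regularity can fail on non-pseudoconvex domains \cite{Bar84}, and even on pseudoconvex ones \cite{Christ}. This matters however nice $\Omega_0$ may be, because arbitrarily small perturbations of a weakly pseudoconvex domain are not pseudoconvex.

Our main result, Theorem \ref{SET}, is that the second part needs no geometric hypothesis at all:

\begin{quote}\sl
Let $\Omega_j\to\Omega_0$ and $\Omega_j'\to\Omega_0'$ be any convergent sequences of smoothly bounded domains in $\CC^n$. Let biholomorphic maps $F_j\colon\Omega_j\to\Omega_j'$ converge on compact sets to a biholomorphic map that is a diffeomorphism of the closures. Then, for large $j$, the $F_j$ are diffeomorphisms of the closures, and they converge with all derivatives up to the boundary.
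\end{quote}

It follows that on {\it every} smoothly bounded domain in $\CC^n$ the automorphisms that extend to diffeomorphisms of the closure form an open subgroup. In particular, the extension problem has a positive answer for all continuous symmetries. It also follows that the smoothly bounded domains in one biholomorphism class have at most countably many CR-inequivalent boundaries. The ambient space cannot be ignored in such questions: Barrett \cite{Bar86} found biholomorphic domains in complex surfaces whose boundaries are inequivalent.

The consequences for semi-continuity are collected in Theorem \ref{conj}. For identity components, the conjugation theorem holds at every smoothly bounded domain with compact automorphism group. For the full groups it holds whenever orbits keep away from the boundary and the automorphisms of $\Omega_0$ itself are smooth. In particular the Greene--Krantz theorem holds, in all dimensions and for all smooth perturbations, with ``strongly pseudoconvex'' replaced by ``pseudoconvex of finite type.''

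We do not prove that every biholomorphic map between smoothly bounded domains extends smoothly. Nor do we prove that orbits keep away from the boundary when $\Omega_0$ is an arbitrary domain of infinite type.

Here is the method. Suppose that a biholomorphic map $F$ has $k$ bounded derivatives down to distance $y$ from the boundary, and continue it from there to a $C^k$ map $G$. Nothing is known about $F$ in the remaining layer. But $F$ acts isometrically on square integrable $n$-forms, and Bell's integration by parts \cite{Bell81}, applied on both domains at once, shows that $F$ is very close to $G$ in the mean. A cancellation between the two domains makes the square of the error much smaller than $y^k$. This allows us to linearize the condition that $F$ map boundary to boundary. Reflection on transversal complex lines, in the tradition of Lewy, Pinchuk, and Nirenberg--Webster--Yang \cite{NWY}, then bounds the normal component of a high derivative of $F$. At this point one would classically use the Levi form to bound the other components. We use instead an argument in the spirit of H. Cartan: a holomorphic vector field that is almost complex tangential can be integrated for a definite complex time, and the maximum principle applies along its orbits. The result is a gain of one derivative, which lets $y$ decrease to zero.

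Sections 2, 3 and 4 treat the three parts in order. Section 3 uses only the definitions from Section 2.

\section{Normal Families and Stably-Interior Points}

A {\it smoothly bounded domain} is a bounded connected open set $\Omega\subset\CC^n$ with $C^\infty$ boundary. We describe it by a smooth function $\rho$ on $\CC^n$ that is {\it positive} on $\Omega$, negative off $\overline\Omega$, equal to the signed distance near $\partial\Omega$, and constant near infinity. We write $\Omega^y=\{\rho\ge y\}$, and $\partial\rho\cdot v=\sum v_l\,\partial\rho/\partial z_l$.

\begin{definition}\rm
Smoothly bounded domains $\Omega_j$ {\it converge} to $\Omega_0$ if such functions can be chosen, equal to the signed distance on collars of a fixed width, so that $\rho_j\to\rho_0$ uniformly with all derivatives. This is the usual $C^\infty$ topology. Following \cite{GKim}, we call $o\in\Omega_0$ {\it stably interior} if the orbits $\Aut(\Omega_j)o$ lie in one compact subset of $\Omega_0$ for all large $j$.
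\end{definition}

We shall use the following form of a theorem of H. Cartan.

\begin{lemma}\label{cartan}\sl
Let $\Omega_j\to\Omega_0$. Let $f_j$ and $h_j$ be holomorphic maps into $\Omega_j$ that are defined on any given compact subset of $\Omega_0$ for large $j$, and are inverse to each other wherever they can be composed. Suppose that $f_j\to f$ on compact sets and that $f$ takes some value in $\Omega_0$. Then $f\in\Aut(\Omega_0)$.
\end{lemma}

\pf We may assume that $h_j\to h$. Then $h\circ f$ is the identity on an open set, so by Hurwitz's theorem the Jacobians of $f$ and $h$ have no zeros. Both maps are therefore open and take values in the interior of $\overline\Omega_0$, which is $\Omega_0$. Passing to the limit shows that they are mutually inverse. \epf

\begin{theorem}\label{stable}\sl
Let $\Omega_0$ be a smoothly bounded domain of finite type in the sense of D'Angelo, not necessarily pseudoconvex, with $\Aut(\Omega_0)$ compact. For any sequence $\Omega_j\to\Omega_0$, every point of $\Omega_0$ is stably interior.
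\end{theorem}

The proof does not require a scaled sequence of domains to converge. It uses only the translations that produce the parabolic vector field of Bedford and Pinchuk \cite{BP}. Recall that if functions on a ball are $O(\eps)$ and have uniformly bounded derivatives of all orders, then by interpolation each derivative is $O(\eps^{1-\eta})$ on smaller balls, for every $\eta>0$.

\begin{lemma}\label{discs}\sl
Suppose that $\Omega_j\to\Omega_0$ and that $p\in\partial\Omega_0$ is of finite type. There is $c\in(0,\frac12]$ with this property: if $f_j$ are uniformly bounded holomorphic maps of the unit disc with $f_j(0)\to p$ and $|\rho_j\circ f_j|\le\eps_j\to0$, then $|f_j'(0)|=O(\eps_j^c)$.
\end{lemma}

\pf D'Angelo proved that finite type is determined by a finite jet of the defining function, and that the type stays below a bound depending only on its original value and $n$ when the point and the hypersurface are slightly perturbed (\cite{DA82}; \cite[p.~149, Theorem 11]{DA93}). So there are an integer $m$ and a closed ball $\mathcal Q$ about the $m$-jet of $\rho_0$ at $p$ with the following property. Let $q\in\mathcal Q$, and let $f$ be a holomorphic polynomial curve of degree at most $m$ with $f(0)=0$ and $|f'(0)|=1$. Then the sum $E(q,f)$ of the squares of the derivatives of $q\circ f$ at $0$, of orders $1$ to $m$, is positive.

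The minimum of $E$ over those $f$ whose coefficients are bounded by $R$ is a positive semi-algebraic function of $R\ge 1$. Hence it is at least a constant times $R^{-N}$ for some $N$. Put $\lambda=|f_j'(0)|$, and take the jet of $\rho_j$ at $f_j(0)$ and the jet of $f_j(\zeta/\lambda)-f_j(0)$. Then $R=O(\lambda^{-m})$, and $E=O(\eps_j\lambda^{-2m})$ by interpolation. Thus $\lambda^{mN+2m}=O(\eps_j)$. \epf

\noindent{\bf Proof of Theorem \ref{stable}.}
Suppose not. After passing to a subsequence, there are $F_j\in\Aut(\Omega_j)$ converging to a map that is not an automorphism. By Lemma \ref{cartan} its values lie in $\partial\Omega_0$, so by finite type it is a constant $p$. Let $B_j=(F_j')^{-1}$. Fix a ball $U\Subset\Omega_0$ and put $1/\eps_j=\sup_U\|B_j\|$. Then $\eps_j\to0$.

\step{1}{The size of the image}
We claim that $\eps_jB_j$ is bounded on each compact $K\subset\Omega_0$. (A similar estimate for one-parameter groups is in \cite{FMP}.) Let $v$ be a vector pointing into $\Omega_0$ at $p$. For small $s\ge0$, uniformly in large $j$, the flow $\Psi_s=F_j^{-1}(F_j+sv)$ of the field $B_jv$ is defined and bounded on a fixed connected neighborhood of $K\cup\overline U$. If $s\le\eta\eps_j$, it moves the points of a smaller ball in $U$ by $O(\eta)$. For a small fixed $\eta$, Vitali's theorem then gives $\|\Psi_s'-I\|\le\frac12$ on $K$. Since
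\begin{equation}\label{flow}
\Psi_s(x)-x=\Big(\int_0^s\Psi_\sigma'(x)\,d\sigma\Big)B_j(x)v,
\end{equation}
we get $B_jv=O(1/\eps_j)$ on $K$. Such vectors $v$ span $\CC^n$, which proves the claim.

We may thus assume that $\eps_jB_j\to A\not\equiv0$. Lifting the segment from $F_j(x)$ to the nearest boundary point shows that $\rho_j\circ F_j\ge c_K\eps_j$ on $K$, with $c_K>0$. Cauchy's estimate for $F_j^{-1}$ shows that $\rho_j\circ F_j=O(\eps_j)$ on compact subsets of $\{A\ne0\}$. By Lemma \ref{discs}, $F_j'=O(\eps_j^c)$ on those sets. By the maximum principle, this holds on every compact subset of $\Omega_0$.

\step{2}{Translations}
Fix $o$ with $A(o)\neq0$. Let $u_j$ be $i$ times the inner unit normal at $F_j(o)$, and put $T_j=\eps_j^{-c/2}$. For real $t$ with $|t|\le T_j$, Step 1 gives
$$\rho_j(F_j+\eps_jtu_j)=\rho_j(F_j)+O(\eps_j^{1+c/2})>0$$
on each compact set, for large $j$. So $\Phi_{j,t}=F_j^{-1}(F_j+\eps_jtu_j)$ is defined there, with inverse $\Phi_{j,-t}$.

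Let $K\subset\Omega_0$ be a compact neighborhood of the orbit $\Aut(\Omega_0)o$. For large $j$, the path $\Phi_{j,t}(o)$, $|t|\le T_j$, stays in $K$. Otherwise it would meet $\partial K$ at times $t_j$, and by Lemma \ref{cartan} a limit of $\Phi_{j,t_j}$ would be an automorphism sending $o$ to $\partial K$.

The maps $\Phi_{j,t}$ are uniformly Lipschitz on $K$. Apply the pigeonhole principle to the multiples of $T_j^{1/2}$ in $[0,T_j]$. We obtain $t_j\in[T_j^{1/2},T_j]$ such that $x_j=\Phi_{j,t_j}(o)$ satisfies $|x_j-o|=O(T_j^{-1/(4n)})$.

\step{3}{The contradiction}
Let $Q_j$ be the holomorphic part of the Taylor polynomial of degree $m$ of $\rho_j$ at $F_j(o)$. Up to order $m$, the functions $Q_j\circ F_j$ and $\rho_j\circ F_j$ have the same holomorphic derivatives at $o$. These are $O(\eps_j^{1-\eta})$ by interpolation. For a large fixed $m$, Taylor's formula now gives $Q_j(F_j(x_j))=O(\eps_j^{1-\eta})$. But $F_j(x_j)=F_j(o)+\eps_jt_ju_j$, so
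$$Q_j(F_j(x_j))=\tfrac i2\eps_jt_j+O(\eps_j).$$
These estimates are incompatible when $\eta<c/4$. \epf

\section{Stable Extension of Biholomorphic Mappings}

\begin{theorem}[Stable extension]\label{SET}\sl
Let $\Omega_j\to\Omega_0$ and $\Omega_j'\to\Omega_0'$ be smoothly bounded domains in $\CC^n$. Let $F_j\colon\Omega_j\to\Omega_j'$, $j\ge0$, be biholomorphic, with $F_j\to F_0$ uniformly on compact subsets of $\Omega_0$. Suppose that $F_0$ extends to a $C^\infty$ diffeomorphism of the closures, and let $\Phi$ be a smooth extension of it to $\CC^n$. Then, for all large $j$, $F_j$ extends to a $C^\infty$ diffeomorphism $\overline\Omega_j\to\overline\Omega{}'_j$, and
$$\|F_j-\Phi\|_{C^m(\overline\Omega_j)}\to0\quad\text{for every }m.$$
\end{theorem}

Until the proof is finished, $F\colon\Omega\to\Omega'$ denotes a biholomorphic map between members of the two sequences, with defining functions $\rho,\rho'$ and coordinates $z,z'$.

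\begin{definition}\rm
A {\it $(k,B)$-model for $F$ at depth $y$} is a $C^k$ diffeomorphism $G$ from the $1/B$-neighborhood of $\overline\Omega$ onto an open set such that
\begin{itemize}
\item the $C^k$ norms and Lipschitz constants of $G$ and $G^{-1}$ are at most $B$;
\item $G=F$ on $\Omega^y$;
\item $|\rho'\circ G|\le y$ on $\partial\Omega$.
\end{itemize}
\end{definition}

A model at one depth is also a model at every greater depth.

\begin{proposition}\label{gain}\sl
There is $k_0=k_0(n)$ with the following property. For $k\ge k_0$ and $B\ge1$ there are $y_0,C>0$ such that, if $F$ has a $(k,B)$-model $G$ at depth $y\le y_0$, then
$$\|F\|_{C^{k+1}(\Omega^{y/2})}\le C\qquad\text{and}\qquad|\rho'\circ G|\le y^2\ \text{ on }\partial\Omega.$$
\end{proposition}

In the proof, $\lesssim$ and $O(\cdot)$ involve constants depending on $k$, $B$ and the two sequences of domains, but not on $F$, $G$ or $y$. The letter $\kappa$ denotes exponents that may change from line to line and {\it depend only on $n$}. We take $k$ large in terms of $n$, and then $y_0$ small. Put
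$$\gamma=\frac1{4n+10},\qquad M=k+3.$$

We record some consequences of the definition. Since $\dbar G=0$ on $\Omega^y$, we have $|\nabla^i\dbar G|\lesssim y^{k-1-i}$ on $\Omega$ for $i\le k-1$. The hypersurface $G(\partial\Omega)$ has bounded $C^k$ geometry and lies within distance $y$ of $\partial\Omega'$. So in the collar coordinates $(s,\rho')$, $s\in\partial\Omega'$, it is a graph $\rho'=\beta(s)$ with $\|\beta\|_{C^k}\lesssim1$, and $G(\Omega)$ is obtained from $\Omega'$ by moving the boundary to this graph. Finally,
\begin{equation}\label{cover}
F(\Omega^y)\supset\{\rho'\ge Cy\}.
\end{equation}
Indeed, the set on the right is connected, meets $F(\Omega^y)=G(\Omega^y)$, and does not meet its boundary.

\subsection{A Mean Square Estimate}

The first lemma is Bell's integration by parts, with the error terms recorded.

\begin{lemma}\label{bell}\sl
Let $N\le k$, $\chi\in C^N(\overline\Omega)$, and $a\in C^1(\Omega)\cap L^1(\Omega)$.
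\begin{itemize}
\item[\rm(i)] If $a$ is holomorphic near the support of $\chi$, then
$|\int_\Omega a\chi|\lesssim\|\chi\|_{C^N}\int_{\operatorname{supp}\chi}\rho^N|a|$.
\item[\rm(ii)] If $a=0$ on $\Omega^y$ and $|\dbar a|\le h$, then
$$\Big|\int_\Omega a\chi\Big|\lesssim y^N\|\chi\|_{C^N}(\|a\|_{L^1}+h)+h\sup_{\Omega\setminus\Omega^y}|\chi|.$$
\item[\rm(iii)] Every smooth $(0,n)$-form on $\CC^n$ can be written near $\overline\Omega$ as $\dbar(\rho\sigma)+O(|\rho|^k)$, with $\sigma$ a smooth $(0,n-1)$-form.
\end{itemize}
\end{lemma}

\pf Away from the boundary there is nothing to prove. Near it, choose a $(0,1)$ vector field $\overline L$ with $\overline L\rho=1$. Iterating the identity
$$(i+1)\rho^i\chi=\operatorname{div}(\rho^{i+1}\chi\overline L)-\rho^{i+1}\operatorname{div}(\chi\overline L)$$
gives $\chi=\rho^N\chi_N+\operatorname{div}\big(\sum_{i<N}\rho^{i+1}\chi_i\overline L\big)$, where $\chi_i$ is obtained from $\chi$ by a differential operator of order $i$. This proves (iii). Now multiply by $a$ and integrate by parts. There is no boundary term, because $a\in L^1$ and the vector field is $O(\rho)$. This proves (i). For (ii), use also the interpolation inequality $y^i|\nabla^i\chi|\lesssim\sup_{\Omega\setminus\Omega^y}|\chi|+y^N\|\chi\|_{C^N}$ on $\Omega\setminus\Omega^y$. \epf

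Let $J=\det F'$ and $J_G=\det(\partial G_i/\partial z_l)$. For $p\in\{1,z_1',\dots,z_n'\}$ put
$$a_p=J\,p(F)-J_G\,p(G),\qquad\eps=y^{k-2}+\sum_p\|a_p\|_{L^2(\Omega)}.$$
Change of variables shows that $\eps\lesssim1$. Each $a_p$ vanishes on $\Omega^y$, and $|\dbar a_p|\lesssim y^{k-2}$.

\begin{lemma}\label{L2}\sl
We have
\begin{gather}
\eps^2\lesssim y^{(1+2\gamma)k},\label{small}\\
|F-G|+\rho\,|\nabla(F-G)|\lesssim\eps\rho^{-n}\quad\text{where }\rho^{n+2}\ge\eps,\label{point}\\
\|\rho'\circ G\|_{C^1(\partial\Omega)}\lesssim\eps y^{-\kappa}.\label{mis}
\end{gather}
Moreover, for real $\chi\in C^2_c(\CC^n)$,
\begin{equation}\label{expand}
\begin{split}
\int_{\Omega'}\chi-\int_{G(\Omega)}\chi
={}&2\re\int_\Omega\overline{J_G}\,\big[\chi(G)(J-J_G)+\partial\chi(G)\cdot J(F-G)\big]\\
&+O(\eps^2\|\chi\|_{C^2}).
\end{split}
\end{equation}
\end{lemma}

It is essential that the exponent in \eqref{small} exceeds $k$ by a fixed fraction of $k$.
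\medskip

\pf
\step{1}{A first bound}
Fix $p$ and let $\omega=p\,dz_1'\wedge\dots\wedge dz_n'$. Let $D=a_p\,dz_1\wedge\dots\wedge dz_n$. This is $F^*\omega$ minus the $(n,0)$-part of $G^*\omega$, so
\begin{equation}\label{two}
\|a_p\|_{L^2}^2=c_n\Big(\int_\Omega D\wedge F^*\overline\omega-\int_\Omega D\wedge G^*\overline\omega\Big).
\end{equation}
By Lemma \ref{bell}(iii) on $\Omega'$, write $\overline\omega=\dbar\eta+O(|\rho'|^k)$ with $\eta=\rho'\sigma$. The $(n,0)$-form $F_*D$ has $L^2$ norm $O(\eps)$, and by \eqref{cover} it is supported where $\rho'\le Cy$.

The form $dD$ has type $(n,1)$, so the coefficients of $F_*(dD)$ are bounded by a constant times $y^{k-2}|\det(F^{-1})'|\,|(F^{-1})'|$. Since $|(F^{-1})'|\lesssim1/\rho'$ by Cauchy's estimate, and $\eta=O(\rho')$, we obtain
\begin{equation}\label{density}
|dD\wedge F^*\eta|\lesssim y^{k-2}|J|\,dV.
\end{equation}
Stokes' theorem on $\Omega'$ therefore applies, and gives
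\begin{equation}\label{first}
\int_\Omega D\wedge F^*\overline\omega=(-1)^{n+1}\int_\Omega dD\wedge F^*\eta+O(\eps y^k).
\end{equation}
This is $O(y^{k-2})$. So is the second integral in \eqref{two}, by Lemma \ref{bell}(ii). Hence
\begin{equation}\label{crude}
\eps^2\lesssim y^{k-2}.
\end{equation}

\step{2}{Consequences}
The components of $J(F-G)$ are $a_{z_l'}-G_la_1$. Thus $J-J_G$ and $J(F-G)$ are $O(\eps)$ in $L^2$. Interior estimates for $\dbar$ give $|a_p|\lesssim\eps\rho^{-n}$. Where $\rho^{n+2}\ge\eps$, it follows that $|J|\gtrsim1$ and $|F-G|\lesssim\eps\rho^{-n}$. The gradient bound in \eqref{point} follows because $\Delta(F-G)=O(y^{k-2})$.

For \eqref{expand}, expand the right side of $\int_{\Omega'}\chi=\int_\Omega\chi(F)|J|^2$ to first order about $(G,J_G)$. The remainder is bounded by a constant times $\|\chi\|_{C^2}(|J-J_G|^2+|J(F-G)|^2)$. Also $|J_G|^2$ differs from the real Jacobian of $G$ by $O(|\dbar G|^2)=O(\eps^2)$.

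Given a function $\phi$ on $\partial\Omega'$, choose $\chi$ so that $\chi\,dV=\phi(s)\,ds\,d\rho'$ near $\partial\Omega'$. The left side of \eqref{expand} is then $\int\phi\beta\,ds$, so $|\int\phi\beta\,ds|\lesssim\eps\|\phi\|_{C^2}$. Take for $\phi$ a kernel of width $y$ and mass one whose moments of orders $1$ to $k-1$ vanish in local coordinates. We get $|\beta|\lesssim y^k+\eps y^{-2n-1}$. Interpolation with the $C^k$ bound gives \eqref{mis}.

\step{3}{Cancellation}
By \eqref{mis} we can write $\rho'\circ G=b+\rho\,b_1$ on $\overline\Omega$, where $b$ and $b_1$ are bounded in $C^{k-1}$ and $\|b\|_{C^1}\lesssim\eps y^{-\kappa}$. The form $\eta_1=G^*\eta-b\,G^*\sigma$ vanishes on $\partial\Omega$. Put
$$r=G^*\overline\omega-d\eta_1=G^*(\overline\omega-\dbar\eta)-G^*(\partial\eta)+d(b\,G^*\sigma).$$
This form is bounded in $C^{k-2}$. Its $(0,n)$-part is $O(\eps y^{-\kappa})$ on $\Omega\setminus\Omega^y$, because the $(0,n)$-part of $G^*(\partial\eta)$ contains a factor $\dbar G$. By Lemma \ref{bell}(ii) and Stokes' theorem,
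$$\int_\Omega D\wedge G^*\overline\omega=(-1)^{n+1}\int_\Omega dD\wedge\eta_1+O(\eps y^{k-\kappa}).$$
Here $\eta_1$ may be replaced by $G^*\eta$ within the same error. Subtracting from \eqref{first} gives
$$\|a_p\|_{L^2}^2\lesssim\eps y^{k-\kappa}+\Big|\int_\Omega dD\wedge(F^*\eta-G^*\eta)\Big|.$$
Let $\delta=\eps^{1/(n+2)}$. Where $\rho\ge\delta$, \eqref{point} gives $|F^*\eta-G^*\eta|\lesssim\delta$. By \eqref{density}, the rest of the integral is at most a constant times
$$y^{k-2}\int_{0<\rho<\delta}(|J|+1)\lesssim y^{k-2}(\delta+\eps).$$
Hence $\eps^2\lesssim y^{k-\kappa}\eps^{1/(n+2)}$. Inserting \eqref{crude} on the right gives $\eps^2\lesssim y^{k+k/(2n+4)-\kappa}$, which implies \eqref{small} for large $k$. \epf

For large $k$, \eqref{small} and \eqref{mis} give the second assertion of Proposition \ref{gain}.

\subsection{Reflection on Transversal Lines}

By \eqref{small} and \eqref{point}, both $F'$ and $(F')^{-1}$ are bounded where $\rho\ge y^2$. For a constant unit vector $e$, let $\partial_e$ be the holomorphic derivative in the direction $e$. Consider the holomorphic vector field
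$$V_e=(F')^{-1}\,\partial_e^MF.$$

\begin{lemma}\label{reflect}\sl
Suppose that $y^{1+\gamma}\le\rho(x)\le y_0$ and that $e$ makes an angle at most $\pi/3$ with the inner normal at $x$. Then
$$|\partial\rho\cdot V_e|(x)\lesssim1+\sup_{|z-x|\le\rho(x)/2}\Big(\sum_{i<M}|\nabla^iF|+\rho\,|\nabla^MF|\Big).$$
\end{lemma}

\pf Let $d=\rho(x)$. Replacing $y$ by $d$ if $d>y$, we may assume that $y^{1+\gamma}\le d\le y$. Let $U$ be a ball of small fixed radius about the boundary point nearest to $x$.

\step{1}{A holomorphic substitute for $F$}
Put $\tau=y^8$ and $Sf(z)=f(z+\tau e)$. The map
$$\widetilde F=F-(I-S)^kF$$
is a linear combination of $SF,\dots,S^kF$, so it is holomorphic near $U\cap\overline\Omega$. Let $\widetilde J$ be its Jacobian determinant. Apply \eqref{point} at the points $z+i\tau e$, $1\le i\le k$, and use $\|(I-S)^kG\|_{C^1}\lesssim\tau^{k-1}$. This gives
\begin{equation}\label{tilde}
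\|\widetilde F-G\|_{C^1(U\cap\overline\Omega)}\lesssim\eps y^{-\kappa}.
\end{equation}
Cauchy's estimates give
\begin{equation}\label{diff}
|\nabla^i(F-\widetilde F)|\lesssim\tau^k\rho^{-k-i}\qquad(i\le M).
\end{equation}

Call a function {\it normalized} if its derivatives of each order $i\le k-1$ are $O(y^{-4i})$. We claim that, for every normalized $\phi$ on $\partial\Omega$ supported in $\frac12U$,
\begin{equation}\label{weak}
\Big|\int_{\partial\Omega}\phi\cdot(\rho'\circ\widetilde F)\Big|\lesssim\eps^2y^{-\kappa}.
\end{equation}

Let $\chi$ be real, normalized, and supported in $G(\frac34U)$. By \eqref{tilde}, the expansion \eqref{expand} also holds with $\widetilde F$, $\widetilde J$, $\widetilde F(U\cap\Omega)$ in place of $F$, $J$, $\Omega'$, and with error $O(\eps^2y^{-\kappa})$. The linear terms of the two expansions differ by a sum of integrals $\int a\chi_1$. Here $a$ is $J-\widetilde J$ or a component of $JF-\widetilde J\widetilde F$, and $\|\chi_1\|_{C^{k-2}}\lesssim y^{-4k}$. Each $a$ is holomorphic and bounded in $L^1$, and by \eqref{diff} it is $O(\tau^k\rho^{-k-n})$ where $\rho\ge\tau$. So Lemma \ref{bell}(i) bounds these integrals by a constant times $y^{-4k}\tau^{k-n-2}\le y^{2k}\le\eps^2$. Therefore
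$$\int_{\Omega'}\chi-\int_{\widetilde F(U\cap\Omega)}\chi=O(\eps^2y^{-\kappa}).$$
Choose $\chi\,dV=\phi_1(s)\,ds\,d\rho'$ near $\partial\Omega'$, and let $\pi$ be the projection of the collar onto $\partial\Omega'$. The left side becomes
$$\int_{\partial\Omega}(\rho'\circ\widetilde F)\,(\pi\circ\widetilde F)^*(\phi_1\,ds).$$
By \eqref{mis} and \eqref{tilde}, $\rho'\circ\widetilde F=O(\eps y^{-\kappa})$ on $\partial\Omega\cap U$. So replacing $\pi\circ\widetilde F$ by $\pi\circ G$ costs $O(\eps^2y^{-\kappa})$. Since $\pi\circ G$ is a $C^k$ diffeomorphism with uniform bounds, \eqref{weak} follows.

\step{2}{The Cauchy integral}
Take unitary coordinates $(\zeta,w)\in\CC^{n-1}\times\CC$ with $\partial_w=\partial_e$, and write $x=(\zeta_0,w_0)$. For $|\zeta-\zeta_0|\le y^4$, the line with this value of $\zeta$ meets $\partial\Omega\cap U$ transversally in a smooth arc $\Gamma_\zeta$. Let $\chi_0(w)$ be a cutoff function of small fixed width that equals $1$ near $w_0$. Set
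$$\Lambda_\zeta(g)=\frac{M!}{2\pi i}\int_{\Gamma_\zeta}\frac{\chi_0\,g\,dw}{(w-w_0)^{M+1}}.$$
Let $\langle\cdot\rangle$ denote the average over $|\zeta-\zeta_0|\le y^4$ against a standard bump function. By \eqref{weak} and \eqref{small},
\begin{equation}\label{avg}
|\langle\Lambda_\zeta(\rho'\circ\widetilde F)\rangle|\lesssim\eps^2y^{-\kappa}d^{-M-1}\lesssim y^{(1+2\gamma)k-\kappa-(1+\gamma)(k+4)}\le1
\end{equation}
when $k$ is large.

Let $P$ be the Taylor polynomial of degree $k-1$ of $F$ at a point of $\Omega^y$ within distance $y$ of $x$. It is holomorphic. It is also the Taylor polynomial of $G$, so its coefficients are bounded and $|\widetilde F-P|\lesssim(|z-x|+y)^k+\eps y^{-\kappa}$. Write
$$\rho'(\widetilde F)=\rho'(P)+2\re\big(\partial\rho'(P)\cdot(\widetilde F-P)\big)+O(|\widetilde F-P|^2).$$
The first term is uniformly smooth, so it contributes $O(1)$ to $\Lambda_\zeta$. The last term contributes $O(1)$ as well, by the comparison of exponents in \eqref{avg}.

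Extend $\partial\rho'(P)|_{\Gamma_\zeta}$ to a smooth function $\xi$ of $w$, with uniform bounds, such that $\dbar\xi=O(|\rho|^{2M+4})$. Put $f=\xi\cdot(\widetilde F-P)$. The middle term above is $f+\overline f$ on $\Gamma_\zeta$. Since $\widetilde F-P$ is bounded and holomorphic, $\dbar f$ and its derivatives of order at most $M+1$ are $O(\rho)$. The Cauchy--Pompeiu formula therefore gives
$$\Lambda_\zeta(f)=\partial_w^Mf(\zeta,w_0)+O(1).$$

To treat $\overline f$, extend $\overline w|_{\Gamma_\zeta}$ in the same way to a function $\theta$. Up to a constant factor, the conjugate of $\Lambda_\zeta(\overline f)$ is
$$\int_{\Gamma_\zeta}\frac{\chi_0f\,d\theta}{(\theta-\overline w_0)^{M+1}}.$$
To first order, $\overline\theta$ is reflection in $\Gamma_\zeta$. Hence $|\theta-\overline w_0|\gtrsim\rho+|w-w_0|$ on the inner side of $\Gamma_\zeta$. Where $\chi_0=1$ we have $d(\chi_0f)\wedge d\theta=O(\rho^{2M+3})$, and elsewhere this form is bounded. Stokes' theorem gives $\Lambda_\zeta(\overline f)=O(1)$. We conclude that
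$$\langle\partial_w^Mf(\zeta,w_0)\rangle=O(1).$$

\step{3}{Return to $F$}
Expand this derivative by Leibniz' rule. By \eqref{diff} we may replace $\widetilde F$ by $F$, since $\tau^kd^{-k-M}\le1$. The terms with fewer than $M$ derivatives of $F$ are allowed by the statement. In the top term we have $\xi(\zeta,w_0)=\partial\rho'(G(x))+O(d)$. Also $|\zeta-\zeta_0|\le d^2$, so Cauchy's estimate bounds $\partial_w^MF(\zeta,w_0)-\partial_w^MF(x)$ by a constant times $d\sup|\nabla^MF|$. This proves the asserted bound for $\partial\rho'(G(x))\cdot\partial_e^MF(x)$.

Finally, by \eqref{point} and \eqref{mis},
$$\partial\rho'(G(x))\,F'(x)=\partial(\rho'\circ G)(x)+O(d)=\mu\,\partial\rho(x)+O(d)$$
for a real number $\mu$. We have $|\mu|\gtrsim1$ because the derivative of $G$ has a bounded inverse. The lemma follows. \epf

\subsection{Almost Tangential Vector Fields}

The next lemma takes the place of a hypothesis on the Levi form. Fix $L\ge M(1+\gamma)/\gamma$ and put
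$$W(r)=r^{-3/2}(1+y/r)^L.$$
Note that $W(r/2)\lesssim W(r)$ and $\int_r^1W\lesssim rW(r)$, and that $rW(r)\ge1$ for $r\le1$.

\begin{lemma}\label{tang}\sl
We have $|\nabla^MF|\lesssim W(\rho)$ on $\Omega$.
\end{lemma}

\pf Let $t$ be a large constant, to be fixed at the end. In this proof the implied constants are independent of $t$, and $C_t$ denotes constants that may depend on it. Put
$$A=\sup_\Omega\frac{e^{t|z|^2}|\nabla^MF|}{W(\rho)}.$$
By Cauchy's estimates and the choice of $L$, the quotient is at most $C_t$ where $\rho\le2y^{1+\gamma}$, and also where $\rho\ge1/(4t)$. In particular $A$ is finite. It suffices to derive a contradiction when $t$ is large and $A$ exceeds a sufficiently large $C_t$.

Choose $x_0$ at which the quotient is at least $A/2$, and let $d=\rho(x_0)$. Then $2y^{1+\gamma}<d<1/(4t)$. By polarization there is a unit vector $e$, at angle at most $\pi/6$ from the inner normal at $x_0$, with $|V_e(x_0)|\gtrsim|\nabla^MF(x_0)|$. Let
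$$R=\{z:|z-x_0|<r_0,\ d/2<\rho(z)<2d\},$$
where $r_0$ is independent of $t$ and so small that Lemma \ref{reflect} applies to $e$ throughout $R$.

Integrate along inner normals up to depth $1/t$. On these segments $e^{t|z|^2}$ changes by a bounded factor, so
$$|\nabla^iF|\lesssim Ae^{-t|z|^2}\rho W(\rho)+C_t\qquad(i<M,\ \rho\le1/t).$$
Since $A$ is large, the first term absorbs the second. Now consider the holomorphic vector field
$$X=\frac{\exp\big(t|x_0|^2+2t\,\overline x_0\cdot(z-x_0)\big)}{A\,W(d)}\,V_e.$$
By the definition of $A$ and Lemma \ref{reflect},
$$|X(x_0)|\gtrsim1,\qquad|X|\lesssim e^{-t|z-x_0|^2}\ \text{ on }R,\qquad|\partial\rho\cdot X|\lesssim d\ \text{ on }R.$$

Let $z(\lambda)$ be the complex integral curve of $X$ with $z(0)=x_0$. While it is in $R$, it moves at speed $O(1)$, and $\rho$ changes along it at speed $O(d)$. So it exists and stays in $R$ on a disc $|\lambda|\le c_1$, with $c_1$ independent of $t$. Since $|z'(0)|\gtrsim1$ and $z'$ is bounded, there are $c_2,c_3>0$, also independent of $t$, such that $|z(\lambda)-x_0|\ge c_3$ on the circle $|\lambda|=c_2$. The maximum principle for $z'$ gives
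$$1\lesssim|z'(0)|\lesssim e^{-tc_3^2}.$$
This is false for large $t$. \epf

On $\Omega^{y/2}$ the lemma says that $|\nabla^{k+3}F|\lesssim\rho^{-3/2}$. Integrating along normals bounds the derivatives of order at most $k+1$. This completes the proof of Proposition \ref{gain}. \epf

\subsection{The Extension Theorem and Its Consequences}

\noindent{\bf Proof of Theorem \ref{SET}.}
Take $k=k_0$. The map $\Phi$ is a diffeomorphism near $\overline\Omega_0$. So there are $B$ and $\eta>0$ such that, for large $j$, every map within $C^k$ distance $\eta$ of $\Phi$ satisfies the first condition for a $(k,B)$-model on $\Omega_j$. The sets $\Omega_j^y$, for small $y$, admit $C^k$ extension operators of uniformly bounded norm. Extend $F_j-\Phi$ from $\Omega_j^y$ by such an operator, add $\Phi$, and call the result $G_{j,y}$.

Let $y_0$ and $C$ be as in Proposition \ref{gain}. If $\|F_j\|_{C^{k+1}(\Omega_j^y)}\le C$, then for all small $r>0$
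\begin{equation}\label{close}
\|F_j-\Phi\|_{C^k(\Omega_j^y)}\le C'r+\|F_j-\Phi\|_{C^k(\Omega_j^r)}.
\end{equation}
For fixed $r$ the last term tends to zero. So there is $j_0$, {\it independent of $y$}, such that this $C^{k+1}$ bound implies $\|G_{j,y}-\Phi\|_{C^k}\le\eta$ when $j\ge j_0$.

Suppose that $j\ge j_0$ and that $G_{j,y}$ is a model at depth $y\le y_0$. By the proposition, $G_{j,y/2}$ satisfies the first condition for a model. It agrees with $G_{j,y}$ on $\Omega_j^y$, so the two maps differ by $O(y^k)$ on $\partial\Omega_j$. Hence $|\rho_j'\circ G_{j,y/2}|\le y^2+O(y^k)\le y/2$ there, provided $y_0$ was chosen small. Thus $G_{j,y/2}$ is a model at depth $y/2$.

Convergence on compact sets gives $G_{j,y_0}\to\Phi$ in $C^k$. So $G_{j,y_0}$ is a model at depth $y_0$ for large $j$. By induction, $F_j$ has a model at every depth $2^{-i}y_0$, and therefore $\|F_j\|_{C^{k+1}(\Omega_j)}\le C$. By \eqref{close}, $F_j$ has an extension to $\CC^n$ that tends to $\Phi$ in $C^k$. In particular it is a $C^k$ diffeomorphism of the closures.

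Now let $m\ge k_0$, and suppose that these $F_j$ are uniformly bounded in $C^m(\Omega_j)$. Extending them from $\Omega_j^y$ gives $(m,B_m)$-models at all small depths $y$, with $B_m$ independent of $j$ and $y$. The proposition then gives a uniform bound in $C^{m+1}(\Omega_j)$. No further condition on $j$ arises. So the $F_j$ are smooth up to the boundary, with uniform bounds of every order. Interpolation gives the asserted convergence. \epf

\begin{remark}\rm
For a given $k$, the constants in Proposition \ref{gain} involve only finitely many derivatives of $\rho$ and $\rho'$, their number depending on $k$ and $n$. We have not tried to make these numbers small. For strongly pseudoconvex domains, far better values are in \cite{GKKS}.
\end{remark}

Call a biholomorphic map {\it regular} if it extends to a $C^\infty$ diffeomorphism of the closures. Let $\Aut_0(\Omega)$ be the identity component of $\Aut(\Omega)$.

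\begin{corollary}\label{cor}\sl
Let $\Omega$ be any smoothly bounded domain in $\CC^n$.
\begin{itemize}
\item[\rm(1)] The regular automorphisms form an open subgroup of $\Aut(\Omega)$, on which the compact-open and $C^\infty(\overline\Omega)$ topologies agree. It contains $\Aut_0(\Omega)$. Every holomorphic vector field on $\Omega$ whose real flow is complete is smooth on $\overline\Omega$.
\item[\rm(2)] Let $\Omega_t$, $0\le t\le1$, be a continuous path of smoothly bounded domains. Let $F_t\colon\Omega\to\Omega_t$ be biholomorphic and continuous in $t$, uniformly on compact sets. If one $F_t$ is regular, then all are.
\item[\rm(3)] The smoothly bounded domains biholomorphic to $\Omega$ fall into at most countably many classes under regular biholomorphic maps.
\end{itemize}
\end{corollary}

\pf For (1), apply Theorem \ref{SET} to constant sequences of domains. A one-parameter group is then continuous in $C^\infty(\overline\Omega)$. The identity \eqref{flow}, which holds for any flow and its generator, shows that the generator is smooth on $\overline\Omega$.

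Next consider all pairs $(\Omega',F)$ with $\Omega'$ smoothly bounded and $F\colon\Omega\to\Omega'$ biholomorphic. They form a second countable space. Call two pairs equivalent if $F_2\circ F_1^{-1}$ is regular. By Theorem \ref{SET}, with the identity as the limit map, the equivalence classes are open. This gives (2) and (3). \epf

\section{Conjugation of the Groups}

We use the following form of Ebin's theorem for manifolds with boundary. It is obtained by passing to an equivariant double; see the proofs of \cite[Theorem 0.1]{GK82}, \cite[Theorem 4.4.1]{GKK} and \cite[Theorem 5.1]{GKKS}.

\begin{quote}\sl
Let $H$ and $H_j$ be compact Lie groups of diffeomorphisms of a compact smooth manifold with boundary. Suppose that every $C^\infty$ neighborhood of $H$ contains $H_j$ for large $j$. Then, for large $j$, some diffeomorphism conjugates $H_j$ into $H$.
\end{quote}

There is also an interior version (\cite[Proposition 2.1]{GKKS} and its proof; \cite[Section 2]{GKim}). Suppose that $\Aut(\Omega_0)$ and the $\Aut(\Omega_j)$ are compact, and that every sequence $g_j\in\Aut(\Omega_j)$, with $j\to\infty$, subconverges on compact sets to an element of $\Aut(\Omega_0)$. Then $\Aut(\Omega_j)$ is isomorphic to a subgroup of $\Aut(\Omega_0)$ for large $j$.

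\begin{theorem}\label{conj}\sl
Let $\Omega_0\subset\CC^n$ be a smoothly bounded domain with compact automorphism group, and let $\Omega_j\to\Omega_0$ be arbitrary smoothly bounded domains. For large $j$ there are diffeomorphisms $\psi_j\colon\overline\Omega_j\to\overline\Omega_0$ such that the following hold.
\begin{itemize}
\item[\rm(1)] In all cases, $\psi_j\circ\Aut_0(\Omega_j)\circ\psi_j^{-1}\subset\Aut_0(\Omega_0)$.
\item[\rm(2)] If the automorphisms of $\Omega_0$ are regular and some point is stably interior, then the automorphisms of $\Omega_j$ are regular and
$$\psi_j\circ\Aut(\Omega_j)\circ\psi_j^{-1}\subset\Aut(\Omega_0).$$
\item[\rm(3)] If $\Omega_0$ is of finite type, then $\Aut(\Omega_j)$ is isomorphic to a subgroup of $\Aut(\Omega_0)$. If in addition $\Omega_0$ is pseudoconvex or $\Aut(\Omega_0)$ is connected, then the conclusion of {\rm(2)} holds.
\end{itemize}
\end{theorem}

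\pf Let $H$ be the group of regular automorphisms of $\Omega_0$. By Corollary \ref{cor} it is open and closed in $\Aut(\Omega_0)$. Fix a closed ball $K\subset\Omega_0$, and measure the distance between maps by the supremum over $K$. Choose $\delta>0$ smaller than the distance from $H$ to $\Aut(\Omega_0)\setminus H$, and smaller than the distance from $H(K)$ to $\partial\Omega_0$. Let
$$H_j=\{g\in\Aut(\Omega_j):\operatorname{dist}(g,H)\le\delta\}.$$
For large $j$ this set is compact, by Lemma \ref{cartan} applied to the fixed domain $\Omega_j$.

By the same lemma, every sequence $g_j\in H_j$ with $j\to\infty$ subconverges to an automorphism of $\Omega_0$ within distance $\delta$ of $H$, and hence to an element of $H$. Products and inverses of such sequences then also subconverge to elements of $H$. So, for large $j$, $H_j$ is a group, and all its elements are within $\delta/2$ of $H$. It is therefore open in $\Aut(\Omega_j)$ and contains $\Aut_0(\Omega_j)$.

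Apply Theorem \ref{SET} to these subsequences. It shows that $H_j$ consists of regular automorphisms for large $j$. Transport $H_j$ to $\overline\Omega_0$ by diffeomorphisms tending to the identity. The same theorem shows that the transported groups eventually lie in any given $C^\infty$ neighborhood of $H$. They are compact Lie groups of diffeomorphisms by Corollary \ref{cor}. Ebin's theorem now conjugates $H_j$ into $H$, and this proves (1).

If some point is stably interior, then $\Aut(\Omega_j)$ is compact for large $j$, and by Lemma \ref{cartan} every sequence $g_j\in\Aut(\Omega_j)$ subconverges to an automorphism of $\Omega_0$. When $H=\Aut(\Omega_0)$, it follows that $H_j=\Aut(\Omega_j)$ for large $j$. This proves (2).

If $\Omega_0$ is of finite type, Theorem \ref{stable} supplies a stably-interior point. The interior version of Ebin's theorem then gives the first assertion of (3). When $\Aut(\Omega_0)$ is connected, its elements are regular by Corollary \ref{cor}. When $\Omega_0$ is pseudoconvex, its Bergman projection preserves $C^\infty(\overline\Omega_0)$ by Catlin's subelliptic estimates \cite{Catlin}, so its automorphisms are regular by the theorem of Bell and Ligocka \cite{BL}. In both cases (2) applies. \epf

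\end{document}
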